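\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{The Plancherel formula for the $q$-deformations of real semisimple groups}
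\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Harish-Chandra's Plancherel theorem for De Commer's $q$-deformation of an arbitrary real semisimple group, for every $0<q<1$. The regular representation is a direct integral of representations parabolically induced from the discrete series of Levi subgroups. We show that these are almost everywhere irreducible, we count their repetitions, and we express the Plancherel density through formal degrees and a $c$-function. To do so, we extend parabolic induction and the Harish-Chandra homomorphism from $\mathrm{SL}(2,\mathbb{R})$ to all groups and all standard parabolic subgroups.
\end{abstract}

\maketitle

\section*{Introduction}

Harish-Chandra's Plancherel theorem \cite{HC} reduces harmonic analysis on a real semisimple group $G$ to the discrete series. The regular representation is a direct integral of representations induced from the discrete series of Levi subgroups. The density of this integral is governed by the $c$-function, which records how matrix coefficients behave at infinity.

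De Commer \cite{DC1} has attached to $G$ and to a parameter $0<q<1$ a Hecke algebra $R_q(\mathfrak g,K)$ and a C*-algebra $C^*_q(G)$. They have a regular representation \cite{DCDT}, whose decomposition is known when $G$ is complex \cite{VYP} and when $G=\mathrm{SL}(2,\mathbb R)$ \cite{DC2}. For the latter group, Gaudillot-Estrada \cite{GE1} constructed a parabolic induction functor and a Harish-Chandra isomorphism. Little is known about the representations of the other real forms, see \cite{GE3}.

In this paper we prove the Plancherel theorem for every $G$ and every $q$. As in \cite{DC1}, $G$ is the group of real points of a simply connected complex semisimple group. Let $\Sigma$ index its simple restricted roots. Each $I\subset\Sigma$ defines a Levi subgroup $L_I$, which has its own $q$-deformation, and we construct a functor $\Ind$ from the unitary modules of that deformation to unitary $(\mathfrak g,K)_q$-modules.

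We write $\mu$ and $\mu_I$ for the Plancherel measures of the deformations of $G$ and $L_I$, and $\cD_I$ for the discrete series of the latter modulo the center. The set $\cD_I$ is a countable union of orbits of a compact torus $\cT_I$. On it we have $\mathrm d\mu_I=d(\delta)\,\mathrm d\chi$, where $d(\delta)$ is the formal degree and $\chi$ the central character. Let $n_I$ be the number of parabolic subgroups of $G$ with Levi factor $L_I$. Finally, to a finite dimensional $U_q(\mathfrak u)$-module $Y$ we attach an algebra $\cR(Y)$, the analogue of the convolution algebra of $Y$-spherical functions. It carries a trace $\varphi$, the analogue of evaluation at the identity.

\begin{theoremA}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item After removal of a null set from $\bigsqcup_I\cD_I$, the module $\Ind(\delta)$ is irreducible for each $\delta\in\cD_I$, and it is induced from exactly $n_I$ elements of this union. They belong to Levi subgroups conjugate to $L_I$.
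\item For every $Y$ and every $f\in\cR(Y)$,
$$\varphi(f)=\sum_{I\subset\Sigma}\frac1{n_I}\int_{\cD_I}\Tr\big(\Ind(\delta)(f)\big)\,m_I(\delta)\,\mathrm d\mu_I(\delta).$$
\item The density $m_I$ is positive almost everywhere. On each orbit of $\cT_I$ it is the restriction of a meromorphic function, and it is given by
$$\delta(\bc_I)\,\delta(\bc_I)^*=m_I(\delta)^{-1}\,\delta(Q_I).$$
Here $\bc_I$ is the $c$-function and $Q_I$ a constant positive operator, both defined in Theorem \ref{asymptotics}.
\end{enumerate}
\end{theoremA}

In particular the regular representation has no singular continuous spectrum. The main step is a comparison of the Plancherel measures of $G$ and $L_I$ which holds on the whole unitary dual of $L_I$.

\begin{theoremB}
Let $I\subset\Sigma$. There are a $\mu_I$-conull Borel set $\Omega_I$ and a function $m_I:\Omega_I\to(0,\infty)$ such that $\Ind$ maps $\Omega_I$ to the unitary dual of $C^*_q(G)$ with finite fibers, and
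$$\mu(\Ind\mathcal B)=\int_{\mathcal B}m_I\,\mathrm d\mu_I$$
for every Borel set $\mathcal B\subset\Omega_I$ on which $\Ind$ is injective.
\end{theoremB}

Like the Plancherel formula for $p$-adic groups \cite{Wa}, Theorem A takes the discrete series and their formal degrees as its input. We do not classify them here, and we do not evaluate $\bc_I$ in closed form.

\subsection*{Related works}
The Plancherel formula for complex quantum groups is due to Buffenoir and Roche \cite{BR} for $\mathrm{SL}(2,\C)$, and to Voigt and Yuncken \cite{VYP} in general. Only the minimal principal series occurs there. For $\mathrm{SL}(2,\mathbb R)$, see \cite{DC2} and also \cite{GE2}. When $Y$ is trivial, $\cR(Y)$ is the algebra of quantum zonal spherical functions, which Letzter \cite{Le3} identified with Macdonald polynomials for reduced restricted root systems.

Our strategy comes from the classical theory. Extracting constant terms by means of the center is Harish-Chandra's idea. Comparing Plancherel measures through asymptotics at infinity is Bernstein's, see \cite{Be}; it was developed in \cite{SV,DKKS}, and Section 5 is modeled on these works. Related arguments appear in \cite{HT}, and Opdam \cite{Op} proved a theorem of the same shape for affine Hecke algebras. Our central elements are quantum traces of $K$-matrices, in the spirit of \cite{Dr,Ko}.

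The new ingredient is an estimate which replaces the geometry at infinity of $G$. The structure constants of $\cR(Y)$ depend analytically on $q^\lambda$, where $\lambda$ is a spherical weight, and they tend to those of a Levi subgroup when $\lambda$ goes to infinity.

\subsection*{Structure of the paper}
Section 1 introduces the algebras $\cR(Y)$ and Section 2 their central elements. Section 3 deals with unitarity and parabolic induction. The asymptotic estimates are proved in Section 4. Theorem B is proved in Section 5 and Theorem A in Section 6.

\section{The deformed Hecke algebras}

We first recall the deformation. We then embed its Hecke algebras into those of the Levi subgroups.

\subsection*{Conventions and notations}
We fix $0<q<1$ and a simply connected compact semisimple group $U$, with maximal torus $T$, weight lattice $\mathbf P$, simple roots $\alpha_i$, Weyl group $W$ and half-sum of positive roots $\rho$. The Hopf $*$-algebra $U_q(\mathfrak u)$ is normalized by
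$$\Delta(E_i)=E_i\otimes1+k_i\otimes E_i,\qquad E_i^*=F_ik_i.$$
We adjoin to it the elements $t\in T_\C$ as grouplike elements. They act on a vector of weight $\nu$ by $t^\nu$. In particular $k_\gamma$ acts by $q^{(\gamma,\nu)}$, and $S^2=\mathrm{Ad}\,k_{-2\rho}$.

The letters $V,V',Y$ denote finite dimensional unitary modules with weights in $\mathbf P$, and $V_\lambda$ is the simple one of highest weight $\lambda$. We write $u_{\xi,\eta}(x)=\langle\xi,x\eta\rangle$. The Haar state satisfies, for vectors in a simple module $V$,
\begin{equation}\label{schur}
h(u_{\xi,\eta}u_{\xi',\eta'}^*)=\frac{\langle\xi,\xi'\rangle\langle\eta',k_{-2\rho}\eta\rangle}{\dim_qV},\quad
h(u_{\xi',\eta'}^*u_{\xi,\eta})=\frac{\langle\xi,k_{2\rho}\xi'\rangle\langle\eta',\eta\rangle}{\dim_qV}.
\end{equation}

The group $G$ is given by a Satake diagram with black nodes $X$ and involution $\tau$. Its Cartan involution $\theta$ acts on weights by $\Theta=-w_X\tau$, and $K=U^\theta$. Let $\Sigma$ be the set of $\tau$-orbits of white nodes, and let $\Lambda=(1-\Theta)\mathbf P$ be the lattice of characters of $T$ trivial on $T^\theta$. The monoid $\Lambda^+$ of its dominant elements is generated by a basis $(\omega_j)_{j\in\Sigma}$ of $\Lambda$, where $(\omega_j,\alpha_i)\neq0$ exactly when $i\in j$, see \cite[Ch.~V, \S4]{He}. We write $\lambda=\sum\lambda_j\omega_j$ and $\fa=\mathbb R\Lambda$. Each element of the restricted Weyl group $W_\fa$ is the restriction of an element of $W$ which commutes with $\Theta$ and fixes $\rho_X$.

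Let $B$ be Letzter's left coideal $*$-subalgebra, with the standard parameters \cite{Le1,DCM,DC1}, to which we adjoin $T_\C^\theta$. It is generated by $U_q(\mathfrak g_X)$, by $T_\C^\theta$ and by elements
$$C_i=E_i+y_i\,k_{\alpha_i+\Theta\alpha_i}\qquad(i\notin X),$$
where $y_i$ is a polynomial in the $E_l^*$ of weight $\Theta\alpha_i$. We use two known facts.
\begin{enumerate}[label=(F\arabic*)]
\item The module $V_\lambda$ has a non-zero $B$-fixed vector if and only if $\lambda\in\Lambda^+$. See \cite[\S4]{Le2} and, for real $q$, \cite[\S4]{DCM}. The same is true before adjoining $T^\theta_\C$, so this operation changes neither fixed vectors nor intertwiners.
\item For each $V$ there are a module $V'$ and a $B$-linear bijection $\cK=\cK_0+\cK_1:V\to V'$ of the following form. The map $\cK_0$ sends each weight space $V[\nu]$ onto $V'[\Theta\nu]$, and $\cK_1$ sends it into the sum of the $V'[\nu']$ such that $(\nu'-\Theta\nu,\sum_j\omega_j)<0$. According to conventions, $\cK$ is the universal $K$-matrix or its inverse, see \cite{BK} and \cite[\S4]{DCM}.
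\end{enumerate}

Let $A=\mathcal O_q(K\backslash U)$ be the span of the $u_{\xi,\eta}$ with $\xi$ fixed by $B$. The algebra $U_q(\mathfrak u)$ acts on it through $\eta$. A $(\mathfrak g,K)_q$-module is an $A$-module $\pi$ which is also a sum of $B$-submodules of modules $V$, in such a way that $A\otimes\pi\to\pi$ is $B$-linear. The unitary ones correspond to the representations of $C^*_q(G)$ \cite{DC1}.

\subsection*{Levi subgroups}
For $I\subset\Sigma$, let $U_I\supset T$ be the Levi subgroup of $U$ whose nodes are those of $X$ and of the orbits in $I$. The symbols $W_I$, $\rho_I$, $V^I_\lambda$, $\Lambda_I^+$ refer to $U_I$; thus $\rho_\emptyset=\rho_X$. Keeping only the $C_i$ attached to $I$, we get a left coideal $*$-subalgebra $B_I\subset B$ of $U_q(\mathfrak u_I)$. The pair $(U_q(\mathfrak u_I),B_I)$ defines the $q$-deformation of $L_I$.

Let $\fa_I$ be the span of the $\omega_j$ with $j\notin I$, and $\fa_I^+$ the open cone that they generate. We put $\varpi_I=\sum_{j\notin I}\omega_j$. Once $I$ is fixed, the \emph{degree} of a weight $\nu$ is $(\nu,\varpi_I)$.

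\begin{definition}
We put $\cR=\cR(Y)=\Hom_B(Y,A\otimes Y)$, and we define $\cR_I=\cR_I(Y)$ in the same way from $U_I$ and $B_I$.
\end{definition}

We view the elements of $\cR$ as $\End(Y)$-valued functions on $U_q(\mathfrak u)$. They are of the form
$$[\xi,\Phi]:x\longmapsto(\xi^*x\otimes1)\Phi,\qquad\xi\in V^B,\quad\Phi\in\Hom_B(Y,V\otimes Y).$$
The product is $(fg)(x)=f(x_{(2)})g(x_{(1)})$, that is,
\begin{equation}\label{product}
[\xi',\Phi'][\xi,\Phi]=[\xi\otimes\xi',(1\otimes\Phi')\Phi].
\end{equation}
Taking $V=V_\lambda$ defines a subspace $\cR_\lambda$, and $\cR=\bigoplus_{\lambda\in\Lambda^+}\cR_\lambda$. Likewise $\cR_I=\bigoplus\cR_{I,\lambda}$, and the degree of $\lambda$ is a grading of the algebra $\cR_I$. For $I=\emptyset$ we have
$$\cR_\emptyset=\C[\Lambda]\otimes\End_{B_\emptyset}(Y),$$
which we regard as functions on $T_\C$. We write $e^\lambda$ for the basis of $\C[\Lambda]$.

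The element $k_{\rho-\rho_I}$ is grouplike and central in $U_q(\mathfrak u_I)$. Hence
\begin{equation}\label{HCmap}
f\longmapsto\big(x\in U_q(\mathfrak u_I)\mapsto f(x\,k_{\rho-\rho_I})\big)
\end{equation}
is a homomorphism $\cR\to\cR_I$. These homomorphisms are transitive in $I$.

\begin{lemma}\label{leading}
\leavevmode\begin{enumerate}[label=(\roman*)]
\item The image of $f\in\cR_\lambda$ in $\cR_\emptyset$ is $e^\lambda g+\sum_{\nu<\lambda}e^\nu g_\nu$, and the \emph{leading coefficient} $g$ determines $f$. The same holds in $\cR_I$. In particular the maps \eqref{HCmap} are injective.
\item The top degree component of the image of $f\in\cR_\lambda$ in $\cR_I$ belongs to $\cR_{I,\lambda}$ and has the same leading coefficient. There is an integer $N=N(Y)$ such that this map $\cR_\lambda\to\cR_{I,\lambda}$ is bijective whenever $\lambda_j\geq N$ for all $j\notin I$.
\end{enumerate}
\end{lemma}

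\begin{proof}
Let $\Phi_\beta$ be the component of $\Phi\in\Hom_B(Y,V_\lambda\otimes Y)$ in $V_\lambda[\lambda-\beta]\otimes Y$. Commutation with $E_i$ for $i\in X$, and with $C_i$ for $i\notin X$, gives relations
\begin{equation}\label{recursion}
(E_i\otimes1)\Phi_\beta=\sum_{\beta'<\beta}\mathcal L_{i,\beta,\beta'}(\Phi_{\beta'}),
\end{equation}
where the linear maps $\mathcal L$ involve, on $V_\lambda$, only the operators $k_l$, $E_l^*$ and $k_{\alpha_i+\Theta\alpha_i}$. The $E_i$ have no common kernel on $V_\lambda[\lambda-\beta]$ when $\beta\neq0$, so $\Phi_0$ determines $\Phi$. In particular there is a unique $B$-fixed vector $\xi_\lambda\in V_\lambda$ whose top component is the unit highest weight vector. The leading coefficient of $[\xi_\lambda,\Phi]$ is $q^{(\rho,\lambda)}\Phi_0$. This proves (i).

The top degree part of $V_\lambda$ is $V^I_\lambda$, and $B_I$ preserves the degree. This gives the first claim of (ii). It also shows that (F1) holds for $U_I$. Indeed, a fixed vector has a non-zero top component, which is fixed by $T^\theta$; and existence follows from (F1) after adding a multiple of $\varpi_I$ to the highest weight. By Frobenius reciprocity,
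$$\dim\cR_\lambda=\dim(Y^*\otimes V_\lambda\otimes Y)^B=\sum_{\gamma\in\Lambda}[V_\lambda\otimes Y\otimes Y^*:V_{\lambda+\gamma}],$$
and similarly for $U_I$. Tensor product multiplicities are the classical ones, so by \cite{PRV}
\begin{equation}\label{PRV}
[V_\lambda\otimes V:V_{\lambda+\gamma}]=\dim\{\eta\in V[\gamma]:E_i^{(\lambda,\alpha_i^\vee)+1}\eta=0\text{ for all }i\}.
\end{equation}
When the $\lambda_j$ with $j\notin I$ are large, only the conditions indexed by nodes of $U_I$ remain. Then $\dim\cR_\lambda=\dim\cR_{I,\lambda}$, and our injective map is bijective.
\end{proof}

From now on we regard the maps \eqref{HCmap} as inclusions
$$\cR\subset\cR_I\subset\cR_\emptyset.$$
We denote by $\iota:\cR_{I,\lambda}\to\cR_\lambda$ the inverse of the bijection in (ii), and we extend it by zero to the other $\cR_{I,\lambda}$. For $u$ in $\cR_\lambda$ or $\cR_{I,\lambda}$, we write $|u|$ for the Hilbert--Schmidt norm of its leading coefficient.

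\section{The center}

In this section we produce central elements of $\cR$. We use them to show that $\cR$ is, generically, not much smaller than $\cR_I$.

Define a homomorphism $e^\nu\mapsto z^\nu$ from $\C[\mathbf P]$ to $\cR_\emptyset$ as follows. On a simple $U_q(\mathfrak u_\emptyset)$-submodule of $Y$ of lowest weight $\sigma$, we put
\begin{equation}\label{defz}
z^\nu=q^{(\sigma+\Theta\sigma-2\rho_X,\nu)}\,e^{\nu-\Theta\nu}.
\end{equation}
The weight $\sigma+\Theta\sigma$ depends only on the $B_\emptyset$-type of the submodule, so $z^\nu$ is central. If $\nu\in\Lambda$, then $z^\nu=e^{2\nu}$. The following result extends the computation of the Casimir element in \cite{GE1}.

\begin{theorem}\label{center}
If $\chi\in\C[\mathbf P]^{W_I}$, then $\chi(z)\in\cR_I$.
\end{theorem}

\begin{proof}
Let $b\in\Hom_B(V',V)$ and $\Psi\in\Hom_B(V\otimes Y,V'\otimes Y)$. The function
\begin{equation}\label{loop}
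f(x)=(\Tr_V\otimes\mathrm{id})\big[(S(x_{(1)})\,b\,x_{(2)}\otimes1)\,\Psi\,(k_{2\rho}\otimes1)\big]
\end{equation}
belongs to $\cR$. Indeed it is $[\xi,\Phi]$ for the module $V^*\otimes V'$, with $\xi^*=\mathrm{ev}\circ(1\otimes b)$ and $\Phi=(1\otimes\Psi)(r\otimes1)$, where $r=\sum v^*\otimes k_{2\rho}v$ is the invariant vector of $V^*\otimes V$.

Let $R$ be the universal $R$-matrix. It is the product of $q^{-(\mathrm{wt},\mathrm{wt})}$ and of a series with constant term $1$ whose first leg raises weights and whose second leg lowers them. With $\cK$ as in (F2), take
$$b=\cK^{-1},\qquad\Psi=R_{21}(\cK\otimes1)R.$$
The map $\Psi$ is $B$-linear, because it is the composite of two braidings and of $1_Y\otimes\cK$.

Let us compute $f(t)$ for $t\in T_\C$, using the degree attached to $I=\emptyset$. The operators $R$, $\cK$, $R_{21}$, $\cK^{-1}$ successively send $V_{\geq d}$ to $V_{\geq d}$, $V'_{\leq-d}$, $V'_{\leq-d}$ and $V_{\geq d}$. Only the terms which preserve the degree contribute to the trace. So we may replace $\cK$ by $\cK_0$, and $R$ by the $R$-matrix of $U_\emptyset$.

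It follows that $f(t)$ preserves each simple $U_q(\mathfrak u_\emptyset)$-submodule of $Y$. It commutes with $U_q(\mathfrak g_X)$, so it is a scalar there. We read this scalar on a lowest weight vector, of weight $\sigma$. Only the Cartan parts of the two $R$-matrices contribute, and we get
$$f(t)=\sum_\nu\dim V[\nu]\;t^{\Theta\nu-\nu}\,q^{(2\rho-\sigma-\Theta\sigma,\nu)}.$$
Now replace $t$ by $tk_{\rho-\rho_X}$. As $\Theta(\rho-\rho_X)=\rho_X-\rho$, we obtain $\sum_\nu\dim V[\nu]\,z^{-\nu}$. This proves the theorem for $I=\Sigma$.

For general $I$, the map $e^\nu\mapsto z^\nu$ doubles degrees, and the homogeneous components of an element of $\cR$ lie in $\cR_I$. The character of $V^I_\nu$ is the top degree part of that of $V_\nu$ when $\nu$ is dominant. Together with $e^{-\varpi_I}$, these characters generate $\C[\mathbf P]^{W_I}$.
\end{proof}

Let $\cZ_I\subset\cR_I$ be the image of $\C[\mathbf P]^{W_I}$, and let $\cZ=\cZ_\Sigma$. These are central Noetherian subalgebras. By \eqref{defz}, $\cR_\emptyset$ is a finitely generated $\cZ$-module, and therefore so is $\cR_I$. We put
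$$\bs=z^{\varpi_I}=e^{2\varpi_I},\qquad P_I(x)=\prod_{\nu\in W\varpi_I}(x-z^\nu)\in\cZ[x],$$
so that $P_I(\bs)=0$.

\begin{lemma}\label{conductor}
There is an element $D\in\cZ_I$, divisible by $P_I'(\bs)$, whose top degree component is a power of $\bs$, and such that $D\cR_I\subset\cR[\bs]$.
\end{lemma}

\begin{proof}
The stabilizer of $\varpi_I$ is $W_I$, and the other elements of $W\varpi_I$ have smaller degree. So the top component of $P_I'(\bs)$ is a power of $\bs$. For $\chi\in\C[\mathbf P]^{W_I}$, the polynomial
$$\sum_{w\in W/W_I}(w\chi)(z)\,\frac{P_I(x)}{x-z^{w\varpi_I}}$$
has its coefficients in $\cZ$, and its value at $\bs$ is $\chi(z)P_I'(\bs)$. Thus $P_I'(\bs)\cZ_I\subset\cZ[\bs]$.

Choose generators $u_a\in\cR_{I,\lambda_a}$ of the graded $\cZ_I$-module $\cR_I$. After multiplying them by a power of $\bs$, we may assume that $u_a-\iota(u_a)$ has degree less than $\deg u_a$. Write $u_a-\iota(u_a)=\sum_bn_{ab}u_b$, where $n_{ab}\in\cZ_I$ has degree less than $\deg u_a-\deg u_b$. The top component of $D_0=\det(1-(n_{ab}))$ is $1$, and $D_0u_a\in\cZ_I\cR$ by Cramer's rule. We take $D=P_I'(\bs)D_0$.
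\end{proof}

\section{Unitarity and parabolic induction}

We now equip $\cR$ with an involution and a trace, and we define the objects which appear in Theorem A. Everything in this section applies to $L_I$, with $\rho_I$ in place of $\rho$.

\subsection*{The Plancherel trace}
We write $\tr=\Tr(k_{2\rho}\,\cdot\,)$.

\begin{lemma}\label{trace}
If $b\in\Hom_B(V',V)$ and $b'\in\Hom_B(V,V')$, then $\tr(bb')=\tr(b'b)$.
\end{lemma}

\begin{proof}
Take $Y=\C$. We claim that $\cR\subset\C[\Lambda]^{W_\fa}$. By \eqref{defz} this is true for $\cZ$. The character of $V_\nu$ gives an element of $\cZ$ with leading exponent $\nu-\Theta\nu$. These exponents form a monoid which contains $2\Lambda^+$ and generates $\Lambda$, so it contains a translate of $\Lambda^+$.

Filter $\cR$ by the degree attached to $I=\emptyset$. By the above, $\dim\cZ_{\leq n}\sim\dim\cR_{\leq n}$, and both grow polynomially. If $f\in\cR$ is non-zero, then $f\cZ_{\leq n}$ must meet $\cZ_{\leq n}$ non-trivially for large $n$. So $f$ is a quotient of two elements of $\cZ$, which proves the claim. Taking top degree components, we see that $\cR_I(\C)$ is likewise invariant under the restricted Weyl group of $L_I$.

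The longest element of $W_\fa$ sends $\rho-\rho_X$ to its opposite. In view of the shift in \eqref{HCmap}, this gives $f(k_{2\rho})=f(1)$ for each function $f\in\cR(\C)$. Apply this to \eqref{loop} with $\Psi=b'$.
\end{proof}

In particular $\langle\xi,k_{2\rho}\xi\rangle=\|\xi\|^2$ when $\xi$ is $B$-fixed. For $f\in\cR$, we put
$$f^*(x)=f(S(x)^*k_{2\rho})^*,\qquad\varphi(f)=\tr\big((h\otimes\mathrm{id})f\big).$$
Let $f=[\xi,\Phi]$, and write $\Phi=\sum\eta_k\otimes\Phi_k$ in an orthonormal basis of vectors of weights $\nu_k$. With $a_k=u_{\xi,\eta_k}$, we have
$$f=\sum a_k\otimes\Phi_k,\qquad f^*=\sum q^{(2\rho,\nu_k)}a_k^*\otimes\Phi_k^*.$$
The tensor $\sum q^{(2\rho,\nu_k)}a_k^*\otimes\eta_k$ is the function $x\mapsto k_{2\rho}S(x)\xi$, which is $U_q(\mathfrak u)$-invariant. Hence $f^*\in\cR$.

The inclusions \eqref{HCmap} preserve $*$, and on $\cR_\emptyset$ the operation $*$ is the pointwise adjoint on $T$. So all our algebras are $*$-algebras. Since $(z^\nu)^*=z^{\Theta\nu}$, the subalgebras $\cZ_I$ are $*$-stable, and $\bs$ is unitary. By \eqref{schur} and Lemma \ref{trace}, the spaces $\cR_\lambda$ are mutually orthogonal for $\varphi$, and on $\cR_\lambda$ we have
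$$\varphi(f^*f)=\frac{\|\xi\|^2\tr(\Phi^*\Phi)}{\dim_qV_\lambda}=\varphi(ff^*).$$
Thus $\varphi$ is a faithful positive trace. We write $\|f\|=\varphi(f^*f)^{1/2}$, and $L^2(\cR)$ for the completion.

\subsection*{Unitary modules}
If $\pi$ is a $(\mathfrak g,K)_q$-module, then $\Hom_B(Y,\pi)$ is a right $\cR(Y)$-module for $v\cdot f=\sum\pi(a_k)v\Phi_k$. The modules $A\otimes Y$ are projective generators, and $\cR(Y)$ is the opposite of their endomorphism algebra. So giving $\pi$ amounts to giving a module over each $\cR(Y)$, compatibly with the corner inclusions $\cR(Y)\subset\cR(Y\oplus Y')$.

Suppose that $\pi$ has an inner product for which $B$ acts unitarily. Apply Lemma \ref{trace} to $\Phi$ and to the $B$-linear map $\eta_k\otimes y\mapsto v'^*\pi(a_k)vy$ from $V\otimes Y$ to $Y$. This gives
$$\tr\big(v'^*(v\cdot f)\big)=\sum_kq^{(2\rho,\nu_k)}\tr\big(\Phi_kv'^*\pi(a_k)v\big).$$
Consequently $\pi$ is unitary if and only if each $\Hom_B(Y,\pi)$ is a unitary $\cR(Y)$-module for the inner product $\tr(v'^*v)$. We denote by $\pi[Y]$ the dual Hilbert space, and by $\pi(f)$ the left action of $f$ on it.

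\begin{definition}
Let $\delta$ be a unitary module for the deformation of $L_I$. The unitary $(\mathfrak g,K)_q$-module $\Ind(\delta)$ is defined by $\Ind(\delta)[Y]=\delta[Y]$, the action being restricted from $\cR_I(Y)$ to $\cR(Y)$.
\end{definition}

For $\mathrm{SL}(2,\mathbb R)$ this is the functor of \cite{GE1}, and \eqref{HCmap} accounts for the twist by $k^{1/2}$ used there. Induction in stages holds by construction.

As $\cR\subset\cR_\emptyset$ satisfies the polynomial identities of matrices of size $\dim Y$, we have $\dim\pi[Y]\leq\dim Y$ for each irreducible unitary $\pi$. In particular $C^*_q(G)$ is of type I. The center $\cZ$ acts on $\pi$ through an infinitesimal character $z(\pi)\in T_\C/W$.

The regular representation is a direct sum of the modules $A\otimes Y$, with inner product $h(a^*a')\langle y,y'\rangle$, or of their summands. For such a module $\Hom_B(Y,A\otimes Y)$ is $\cR(Y)$, with the norm defined above. The \emph{Plancherel measure} is the unique measure $\mu$ on the unitary dual such that
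$$\varphi(f)=\int\Tr\pi(f)\,\mathrm d\mu(\pi)\qquad(f\in\cR(Y),\ Y\text{ arbitrary}),$$
see \cite[\S8.8]{Di}. In proofs we fix $Y$ and only consider those $\pi$ with $\pi[Y]\neq0$. Countably many $Y$ suffice, so null sets can be discarded for all $Y$ at once.

\subsection*{Discrete series}
Let $\cT_I=\exp(i\fa_I)\subset T$. For $t$ in its complexification, multiplication by $t^\lambda$ on $\cR_{I,\lambda}$ is an automorphism of $\cR_I$. We denote by $\delta_t$ the twist of $\delta$ by this automorphism; then $z(\delta_t)=t^2z(\delta)$. If $t\in\cT_I$, the automorphism preserves $*$ and the Plancherel trace $\varphi_I$. So $\mu_I$ is $\cT_I$-invariant.

The $e^\nu$ with $\nu\in\Lambda\cap\fa_I$ are central unitaries of $\cR_I$. For a unitary character $\chi$ of this lattice, put $\varphi_{I,\chi}=\sum_\nu\chi(\nu)\varphi_I(e^{-\nu}\,\cdot\,)$. These are positive traces, permuted transitively by $\cT_I$, and $\varphi_I=\int\varphi_{I,\chi}\,\mathrm d\chi$.

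We define $\cD_I$ as the set of atoms of the Plancherel measures of the $\varphi_{I,\chi}$, and the formal degree $d(\delta)$ as the mass of the atom $\delta$. Equivalently, $\delta\in\cD_I$ if
$$\sum_{\lambda\in\Lambda_I^+/(\Lambda\cap\fa_I)}\|\delta|_{\cR_{I,\lambda}}\|^2<\infty$$
for some $Y$ with $\delta[Y]\neq0$. Thus $\cD_I$ is a countable union of $\cT_I$-orbits, on which $\mathrm d\mu_I=d(\delta)\,\mathrm d\chi$.

\section{Asymptotics of the Hecke algebra}

Our aim here is to show that, far in the direction $\varpi_I$, the $\cR$-module $L^2(\cR)$ is exponentially close to the regular representation of $L_I$. For $u\in\cR_I$, we put
$$g_n(u)=\iota(\bs^nu)\in\cR.$$

\begin{theorem}\label{asymptotics}
\leavevmode\begin{enumerate}[label=(\roman*)]
\item The norms $\|g\|$ and $|g|$ on $\cR_\lambda$ are equivalent, uniformly in $\lambda\in\Lambda^+$.
\item For each $f\in\cR$ there is a constant $C$ such that
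$$\|f\,g_n(u)-g_n(fu)\|\leq Cq^n|u|\qquad(n\geq0,\ \lambda\in\Lambda^+,\ u\in\cR_{I,\lambda}).$$
\item There is a positive invertible $Q_I\in\cR_{I,0}=\End_{B_I}(Y)$ such that
$$\lim_n\varphi\big(g_n(u)^*g_n(u')\big)=\varphi_I(u^*u'Q_I)\qquad(u,u'\in\cR_I).$$
\item The elements $\bs^{-n}g_n(1)$ of $\cR_I$ converge in each degree. Their limit $\bc_I$ is a formal series, equal to $1$ plus terms of negative degree.
\end{enumerate}
\end{theorem}

The proof rests on the following lemma. Let $f\in\cR$ and $\gamma\in\Lambda$. We denote by $M_f(\lambda,\gamma)$ the linear map which sends the leading coefficient of $g\in\cR_\lambda$ to that of the component of $fg$ in $\cR_{\lambda+\gamma}$. We define $M_f^I(\lambda,\gamma)$ in the same way in $\cR_I$; it does not depend on the $\lambda_j$ with $j\notin I$. Both maps vanish for $\gamma$ outside a finite set depending only on $f$.

\begin{lemma}\label{tame}
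The function $M_f(\cdot,\gamma)$ is bounded on $\Lambda^+$, and
$$\|M_f(\lambda,\gamma)-M^I_f(\lambda,\gamma)\|\leq C\sum_{j\notin I}q^{\lambda_j}\qquad(\lambda\in\Lambda^+).$$
Moreover, if $g\in\cR_\lambda$ has a fixed leading coefficient, the coefficient of $e^{\lambda-\beta}$ in $g$ converges when the $\lambda_j$ with $j\notin I$ tend to infinity, the others being fixed.
\end{lemma}

\begin{proof}[Proof of the theorem]
Let $H(\lambda)$ be the Gram operator of the inner product of $\cR_\lambda$, acting on the space of leading coefficients. Fix $j\in\Sigma$ and $m\in\{N,N+1\}$, and let $f\in\cR_{m\omega_j}$ have leading coefficient $1$. Then $M_f(\lambda,m\omega_j)$ is the identity. In $\cR_{\Sigma\setminus\{j\}}$, the element $f^*$ is $e^{-m\omega_j}$ plus terms of higher degree. So the lemma gives
$$M_{f^*}(\lambda+m\omega_j,-m\omega_j)=1+O(q^{\lambda_j}).$$
For $\lambda_j\geq N$, the spaces of leading coefficients of $\cR_\lambda$ and $\cR_{\lambda+m\omega_j}$ coincide. Since $f^*$ is the adjoint of $f$, we obtain
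$$H(\lambda+m\omega_j)=\big(1+O(q^{\lambda_j})\big)H(\lambda),$$
uniformly in the other coordinates of $\lambda$.

Every $\lambda$ is reached from a fixed finite set by such steps, with $\lambda_j$ as large as we like at each step. The resulting products converge. So $H$ and $H^{-1}$ are bounded, which is (i). Using both values of $m$, we also see that $H(\lambda+2n\varpi_I)$ converges. Statements (ii) and (iv) now follow from the lemma.

The limit in (iii) therefore exists. It is an inner product $\langle\cdot,\cdot\rangle_\infty$ on $\cR_I$ for which $\bs$ is unitary and the $\cR_{I,\lambda}$ are mutually orthogonal. By (ii), the identity $\langle vu,u'\rangle_\infty=\langle u,v^*u'\rangle_\infty$ holds for $v\in\cR$. By orthogonality it holds for the homogeneous components of such a $v$. Multiplied by powers of $\bs$, these span $\cR_I$, by Lemma \ref{leading}. So the identity holds for all $v\in\cR_I$, and
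$$\langle u,u'\rangle_\infty=\langle1,u^*u'\rangle_\infty.$$
The functional $\langle1,\cdot\rangle_\infty$ vanishes on $\cR_{I,\lambda}$ for $\lambda\neq0$ and is faithful and positive on $\cR_{I,0}$. This proves (iii).
\end{proof}

\begin{proof}[Proof of the lemma]
Compactify $\Lambda^+=\mathbb N^\Sigma$ into $(\mathbb N\cup\{\infty\})^\Sigma$. Fix a point $\bar\lambda$ of this space, and let $I$ be the set of its finite coordinates. For $\lambda$ near $\bar\lambda$, put $x=(q^{\lambda_j})_{j\notin I}$. We show that $M_f(\lambda,\gamma)$ is an analytic function of $x$ near $0$, whose value at $0$ is $M_f^I(\lambda,\gamma)$. By compactness, this implies both estimates. Note that the space of leading coefficients is constant near $\bar\lambda$, by Lemma \ref{leading}.

Let $f=[\xi,\Psi]$ with $\xi\in V$. Let $\Pi$ be the orthogonal projection of $V_\lambda\otimes V$ onto the highest weight vectors of weight $\lambda+\gamma$. By \eqref{product},
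\begin{equation}\label{Mformula}
M_f(\lambda,\gamma)\,\Phi_0=q^{(\rho,\gamma)}\big((\xi_\lambda\otimes\xi)^*\Pi\otimes1\big)(1\otimes\Psi)\Phi.
\end{equation}
This formula only involves the spaces $V_\lambda[\lambda-\beta]$ for $\beta$ in a finite set depending on $V$.

\emph{The weight spaces.} The module $V_\lambda$ is the quotient of the algebra generated by the $E_i^*$ by the left ideal generated by the $(E_i^*)^{(\lambda,\alpha_i^\vee)+1}$. For $\lambda$ near $\bar\lambda$, this identifies $V_\lambda[\lambda-\beta]$ with a fixed vector space. We have
$$E_iE_l^*=q^{-(\alpha_i,\alpha_l)}E_l^*E_i+\delta_{il}\frac{1-k_i^2}{q_i^{-1}-q_i}.$$
So the operators $E_i$, $E_i^*$, $k_i$ and the inner product are polynomial in $x$. The operators $k_{\alpha_i+\Theta\alpha_i}$ are constant, as $\Theta\lambda=-\lambda$.

We claim that at $x=0$ the $E_i$ have no common kernel on this space when $\beta\neq0$. Lusztig's Casimir operator \cite[\S6.1]{Lu} has the form $1+\sum_i\Gamma_iE_i$, where $\Gamma_i$ is a polynomial in the $E_l$ and $E_l^*$. It acts on $V_\lambda[\lambda-\beta]$ by $q^{2(\lambda+\rho,\beta)-(\beta,\beta)}$. This scalar vanishes at $x=0$ if $\beta$ involves a node outside $U_I$, which proves the claim in that case. Otherwise our space is a weight space of the simple module $V^I_\lambda$. By induction on $\beta$, the claim implies that the inner product is still definite at $x=0$.

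\emph{The intertwiners.} By the claim, the operator $\sum_iE_i^*E_i$ is invertible near $x=0$ when $\beta\neq0$. Solving \eqref{recursion} step by step, we see that $\Phi_\beta$ is the image of $\Phi_0$ under a linear map which is analytic in $x$. The same goes for the components of $\xi_\lambda$. This proves the last assertion of the lemma.

\emph{The projection.} The range of $\Pi$ is the common kernel of the operators $E_i\otimes1+k_i\otimes E_i$ on a fixed space. At $x=0$, those indexed by nodes outside $U_I$ reduce to $E_i\otimes1$. The kernel is then graded by the degree of the first leg. In a homogeneous vector of the kernel, a component with minimal $\beta$ is killed by all the $E_i\otimes1$, so that $\beta=0$. Hence the kernel at $x=0$ consists of the $U_I$-highest weight vectors of weight $\lambda+\gamma$ in $V_\lambda^I\otimes V$.

By \eqref{PRV}, this kernel has the same dimension as for $\lambda$ near $\bar\lambda$. The rank of our system is thus maximal at $x=0$, because these $\lambda$ are Zariski dense. So $\Pi$ is analytic in $x$, and its value at $0$ is the corresponding projection for $U_I$.

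We conclude that \eqref{Mformula} is analytic. At $x=0$ it becomes the same formula for $U_I$, the factor $q^{(\rho-\rho_I,\gamma)}$ coming from the shift in \eqref{HCmap}.
\end{proof}

\section{Comparison of the Plancherel measures}

This section is devoted to Theorem B. We fix $I\subset\Sigma$ and write $P_I(x)=\sum z_kx^k$, with $z_k\in\cZ$. As $P_I(\bs)=0$, Theorem \ref{asymptotics} gives
\begin{equation}\label{error}
r_n(u):=\sum_kz_k\,g_{n+k}(u),\qquad\|r_n(u)\|\leq Cq^n|u|
\end{equation}
for $u\in\cR_{I,\lambda}$ and $\lambda\in\Lambda^+$. For an arbitrary $u\in\cR_I$ we still have $\|r_n(u)\|=O(q^n)$. Let $\mathcal X$ be the completion of $\cR_I$ for the norm $\|u\|_\infty^2=\varphi_I(u^*uQ_I)$. We write $P_\pi$ for $P_I$ evaluated at $z(\pi)$. Operators on $\pi[Y]$ are given the Hilbert--Schmidt norm.

\subsection*{Constant terms}

\begin{lemma}\label{constantterm}
For $\mu$-almost every $\pi$ there are linear maps $c_{\pi,s}:\cR_I\to\End(\pi[Y])$, indexed by the roots $s$ of $P_\pi$ of modulus one, such that
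$$\pi(g_n(u))-\sum_ss^n\,c_{\pi,s}(u)$$
decays exponentially for each $u\in\cR_I$. They satisfy
$$c_{\pi,s}(fu)=\pi(f)c_{\pi,s}(u)\quad(f\in\cR),\qquad c_{\pi,s}(\bs u)=s\,c_{\pi,s}(u),$$
and $\int\sum_s\|c_{\pi,s}(u)\|^2\,\mathrm d\mu\leq\|u\|_\infty^2$.
\end{lemma}

\begin{proof}
By \eqref{error}, the function $\sum_nq^{-n}\|\pi(r_n(u))\|^2$ is integrable. So for almost every $\pi$, the sequence $\pi(g_n(u))$ satisfies the linear recurrence with characteristic polynomial $P_\pi$, up to an error $O(q^{n/2})$. By variation of constants, it is the sum of an exponential polynomial in $n$, whose exponents are roots of $P_\pi$, and of a term $O(q^{n/3})$.

Apply Fatou's lemma to the Ces\`aro means of $\|\pi(g_n(u))\|^2$. Their integrals tend to $\|u\|_\infty^2$. So, almost everywhere, the exponential polynomial has no unbounded term, and we get both the expansion and the inequality. The first equivariance property follows in the same way from Theorem \ref{asymptotics}(ii). The second is clear.
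\end{proof}

Let $\tilde\mu$ be the measure on pairs $(\pi,s)$ obtained from $\mu$ and the counting measure in $s$. By the lemma, $u\mapsto(c_{\pi,s}(u))$ extends to a contraction
$$\cW:\mathcal X\longrightarrow\int^\oplus\End(\pi[Y])\,\mathrm d\tilde\mu(\pi,s).$$
It intertwines the commuting normal operators given by $\cZ$ and $\bs$, and hence their functional calculus.

\begin{proposition}\label{isometry}
The map $\cW$ is an isometry.
\end{proposition}

\begin{proof}
Let $s(z)$ be a simple root of $P_I$, depending continuously on $z$ in an open subset of $T_\C/W$. Let $\psi$ be a continuous function with compact support in that set. We put
$$\Xi(z,x)=\psi(z)\frac{P_I(x)}{x-s(z)}=\sum_k\psi_k(z)x^k,\qquad G_n=\sum_k\psi_k(z)\,g_{n+k}(u)\in L^2(\cR).$$

If the $\psi_k$ were elements of $\cZ$, Theorem \ref{asymptotics} would give
$$\lim_n\|G_n\|=\|\Xi(z,\bs)u\|_\infty.$$
The $*$-algebra $\cZ$ acts boundedly on $L^2(\cR)$ and on $\mathcal X$, and the $g_n(u)$ are bounded. By the Stone--Weierstrass theorem, this limit formula therefore holds for continuous $\psi_k$.

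On the other hand, $G_{n+1}-s(z)G_n=\psi(z)r_n(u)$, which is $O(q^n)$ in $L^2(\cR)$. We split $L^2(\cR)$ according to the modulus of $s(z)$.
\begin{itemize}
\item Where $|s|<1$, we have $G_n\to0$ by dominated convergence.
\item Where $|s|>1$, the boundedness of $G_n$ forces $G_n=-\sum_{k\geq n}s^{n-k-1}\psi\,r_k(u)$, which tends to $0$.
\item Where $|s|=1$, the sequence $s^{-n}G_n$ converges. By Lemma \ref{constantterm}, its limit at $\pi$ is $\Xi(z,s(z))\,c_{\pi,s(z)}(u)$.
\end{itemize}
As $\Xi(z,\cdot)$ vanishes at the other roots, we obtain $\lim\|G_n\|=\|\cW\,\Xi(z,\bs)u\|$.

The vectors whose norm is preserved by a contraction form a closed subspace. So it remains to check that the vectors $\Xi(z,\bs)u$ span a dense subspace of $\mathcal X$. The functions $\Xi$ have no common zero $(z,s)$ with $s$ a simple root. It is thus enough that $\delta(P'_I(\bs))\neq0$ for $\mu_I$-almost every $\delta$.

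Let $D$ be as in Lemma \ref{conductor}. For every irreducible $\delta$, the function $t\mapsto\delta_t(D)$ is a Laurent polynomial with non-zero top component. Since $\mu_I$ is $\cT_I$-invariant, $\delta(D)\neq0$ almost everywhere. We conclude because $P_I'(\bs)$ divides $D$.
\end{proof}

\subsection*{Proof of Theorem B}
Suppose that $\delta$ is irreducible and that $\delta(D)\neq0$. By Lemma \ref{conductor}, $\delta(\cR)=\delta(\cR_I)$, so $\Ind(\delta)[Y]$ is irreducible. Moreover $\delta$ is determined by the pair $(\Ind(\delta),\delta(\bs))$. As $\delta(\bs)$ is a root of $P_I$, induction is finite-to-one on these $\delta$.

Conversely, let $(\pi,s)$ be a pair with $c_{\pi,s}\neq0$. By the equivariance of $c_{\pi,s}$ and the irreducibility of $\pi$, the pair defines a representation of the $*$-subalgebra $\cR[\bs^{\pm1}]$ of $\cR_I$. The operator $D$ has dense range in $\mathcal X$, and $\cW$ intertwines it. So $D$ acts by a non-zero scalar for almost every such pair. The representation then extends uniquely to an irreducible $*$-representation $\delta$ of $\cR_I$, through $\delta(u)=\delta(Du)/\delta(D)$. Writing $c(\delta)=c_{\pi,s}(1)$, we get $c_{\pi,s}(u)=\delta(u)c(\delta)$.

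Proposition \ref{isometry} now says that for all $u\in\cR_I$,
$$\int\Tr\big(\delta(u)\,\delta(Q_I)\big)\,\mathrm d\mu_I(\delta)=\int\Tr\big(\delta(u)\,c(\delta)c(\delta)^*\big)\,\mathrm d\tilde\mu(\delta).$$
A positive functional on a type I algebra has a unique disintegration over the spectrum. Hence $\delta(Q_I)\,\mathrm d\mu_I=c(\delta)c(\delta)^*\,\mathrm d\tilde\mu$. As $Q_I$ is invertible, $\mu_I$ is equivalent to the restriction of $\tilde\mu$ to $\{c\neq0\}$. The density $m_I=\mathrm d\tilde\mu/\mathrm d\mu_I$ satisfies
\begin{equation}\label{density}
c(\delta)c(\delta)^*=m_I(\delta)^{-1}\,\delta(Q_I).
\end{equation}
The measure $\tilde\mu$ does not depend on $Y$, so neither does $m_I$. This proves Theorem B. \qed

\medskip
We record what the proof gives in the other direction:
\begin{enumerate}[label=$(\ast)$]
\item Let $\Omega\subset\Omega_I$ be $\mu_I$-conull. For $\mu$-almost every $\pi$, each $s$ with $c_{\pi,s}\neq0$ is equal to $\delta(\bs)$ for some $\delta\in\Omega$ such that $\pi=\Ind(\delta)$.
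\end{enumerate}

\begin{remark}\label{levi}
The results of Sections 2, 4 and 5 hold for a pair $I\subset I'$, with $G$ replaced by $L_{I'}$. One uses $\sum_{j\in I'\setminus I}\omega_j$ in place of $\varpi_I$, and $W_{I'}$ in place of $W$. The weights $\lambda$ are taken modulo $\Lambda\cap\fa_{I'}$, which acts by unitaries preserving leading coefficients. The proofs are otherwise unchanged.
\end{remark}

\section{The Plancherel formula}

Three points remain. We show that the induced discrete series exhaust $\mu$, we identify $c(\delta)$ with the $c$-function, and we count repetitions.

\subsection*{Exhaustion}

\begin{proposition}\label{exhaustion}
The measure $\mu$ is absolutely continuous with respect to the sum of the measures $\Ind_*(\mu_I|_{\cD_I})$, $I\subset\Sigma$.
\end{proposition}

\begin{proof}
We argue by induction on the rank, proving the same statement for the Levi subgroups by means of Remark \ref{levi}. If $c_{\pi,s}\neq0$ for some $s$ and some $I=\Sigma\setminus\{j\}$, we conclude by $(\ast)$, the induction hypothesis and induction in stages. It remains to show that almost every $\pi$ for which all these maps vanish belongs to $\cD_\Sigma$.

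Fix $I=\Sigma\setminus\{j\}$ and an integer $p>|\Sigma|$. Let $u$ run through bases of the spaces $\cR_{I,\lambda}$, $\lambda\in\Lambda^+$, with orthonormal leading coefficients. By \eqref{error} and Theorem \ref{asymptotics}(i), the function
$$\sum_u(1+|\lambda|)^{-p}\Big(\sum_nq^{-n}\|\pi(r_n(u))\|^2+\sum_{n<\deg P_I}\|\pi(g_n(u))\|^2\Big)$$
is integrable, hence finite almost everywhere. So the initial values and the error terms of the recurrence satisfied by $\pi(g_n(u))$ are bounded by $C_\pi(1+|\lambda|)^{p/2}$ and $C_\pi(1+|\lambda|)^{p/2}q^{n/2}$ respectively. The solution depends linearly on these data, and by assumption it has no term of modulus $\geq1$. Therefore
$$\|\pi(g_n(u))\|\leq C'_\pi(1+|\lambda|)^{p/2}\,\kappa_\pi^{\,n}$$
for some $\kappa_\pi<1$.

Every large $\lambda'\in\Lambda^+$ can be written $\lambda+2n\omega_j$, for some $j$, with $\lambda\in\Lambda^+$ and $n$ at least a fixed multiple of $|\lambda'|$. The $g_n(u)$ then form a basis of $\cR_{\lambda'}$ with orthonormal leading coefficients. So $\|\pi|_{\cR_{\lambda'}}\|$ decays exponentially in $|\lambda'|$, and $\pi\in\cD_\Sigma$.
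\end{proof}

\subsection*{The $c$-function}
The root hyperplanes which do not contain $\fa_I$ cut it into $n_I$ chambers. For each chamber $\fc$ there are $w\in W_\fa$ and $I'\subset\Sigma$ such that $w\fc=\fa_{I'}^+$. The set $I'$ and the weight $\varpi_\fc=w^{-1}\varpi_{I'}\in\fc$ depend only on $\fc$, because each $W$-orbit has a unique dominant element. We write the elements of the complexification of $\cT_I$ as $t=t_0\exp\eta$, with $t_0\in\cT_I$ and $\eta\in\fa_I$.

\begin{proposition}\label{cfunction}
Let $\delta\in\cD_I$ and $\pi_t=\Ind(\delta_t)$.
\begin{enumerate}[label=(\roman*)]
\item Let $\fc$ be a chamber and $s(t)=\delta_t(z^{\varpi_\fc})$. For almost every $t\in\cT_I$, the constant term $c_{\pi_t,s(t)}$ relative to $I'$ is non-zero.
\item The series $\delta_t(\bc_I)$ converges when $\eta$ is far inside $\fa_I^+$. It extends meromorphically to a neighborhood of the tube $\{\eta\in\overline{\fa_I^+}\}$, and it equals $c(\delta_t)$ for almost every $t\in\cT_I$.
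\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem B, a property which holds $\mu$-almost everywhere holds at $\pi_t$ for almost every $t\in\cT_I$.

\emph{A bound for all $t$.} If $g$ runs through orthonormal bases of the $\cR_\lambda$, then $\sum_g(1+|\lambda|)^{-p}\|\pi(g)\|^2$ is integrable for $p>|\Sigma|$. So, outside a subset of $\cT_I$ of arbitrarily small measure, $\|\pi_t(g)\|$ is bounded by a fixed polynomial in $|\lambda|$.

The entries of $\pi_t(g)$ are trigonometric polynomials of degree $O(|\lambda|)$. The Remez inequality \cite[\S5.1]{BE} says that a trigonometric polynomial of degree $n$ on the circle, bounded by $1$ outside a set of small measure $\epsilon$, is bounded by $e^{C\epsilon n}$ everywhere. We apply it to one variable at a time. The resulting bound on $\cT_I$ also bounds the Fourier coefficients, whose frequencies lie in the convex hull of $W\lambda$. So for each $\epsilon>0$ and all complex $t$,
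\begin{equation}\label{remez}
\|\pi_t(g)\|\leq C_\epsilon\,e^{\epsilon|\lambda|}\,\|g\|\,\max_{v\in W}|t^{v\lambda}|\qquad(g\in\cR_\lambda).
\end{equation}

\emph{A holomorphic limit.} We now use the objects $g_n=g_n(1)$, $r_n=r_n(1)$ and $P=P_{I'}$ attached to $I'$, and we let $\ell=\deg P$. The scalar $s(t)$ is a root of $P$ at $z(\pi_t)$. It is a unimodular constant times $t^{2\varpi_\fc}$. Write $P(x)/(x-s(t))=\sum p_k(t)x^k$, and put
$$\gamma_n(t)=s(t)^{1-\ell-n}\sum_kp_k(t)\,\pi_t(g_{n+k}).$$
Then $\gamma_{n+1}-\gamma_n=s^{-\ell-n}\pi_t(r_n)$. The components of $r_n$ lie in spaces $\cR_\lambda$ with $\lambda\leq2(n+\ell)\varpi_{I'}$. By \eqref{error} and \eqref{remez}, $\gamma_n$ converges uniformly on the region
$$\max_{v\in W}|t^{2v\varpi_{I'}}|<q^{-1/4}|s(t)|.$$
This is a connected neighborhood of the tube $\{\eta\in\bar\fc\}$, and the limit $\gamma$ is holomorphic on it. By Lemma \ref{constantterm},
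\begin{equation}\label{gamma}
\gamma(t)=s^{1-\ell}P'(s)\,c_{\pi_t,s}(1)\qquad\text{for almost every }t\in\cT_I.
\end{equation}

\emph{The value at infinity.} Let $\eta$ tend to infinity along a ray in $\fc$, and fix a large $n$. The element $\sum_{\nu\in W\varpi_{I'}}z^{n\nu}$ of $\cZ$ is $g_n$ plus components in spaces $\cR_\lambda$ with $\lambda<2n\varpi_{I'}$. For such a dominant $\lambda$, the difference $2n\varpi_{I'}-\lambda$ involves a node outside $U_{I'}$. So these components act in $\pi_t$ by $o(|s|^n)$.

The other roots of $P$ are $o(|s|)$, so the central element itself acts by $s^n(1+o(1))$. Hence $s^{-n}\pi_t(g_n)\to1$ and $\gamma_n(t)\to1$. By uniform convergence, $\gamma(t)\to1$. So $\gamma$ is not identically zero, and it is non-zero almost everywhere on $\cT_I$. With \eqref{gamma}, this proves (i).

Finally take $\fc=\fa_I^+$, so that $I'=I$. The Laurent coefficients of $\gamma$ are the limits of those of the $\gamma_n$. By Theorem \ref{asymptotics}(iv), they are the coefficients of the formal series $s^{1-\ell}P'(s)\,\delta_t(\bc_I)$. The factor $s^{1-\ell}P'(s)$ is a Laurent polynomial which tends to $1$ at infinity in $\fa^+_I$. Dividing by it and using \eqref{gamma}, we obtain (ii).
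\end{proof}

\subsection*{Proof of Theorem A}
Statement (iii) follows from \eqref{density} and Proposition \ref{cfunction}(ii).

Replace each $\cD_I$ by $\cD_I\cap\Omega_I$. By Theorem B, a subset of $\bigsqcup\cD_I$ is then null exactly when its image under $\Ind$ is $\mu$-null. By Proposition \ref{exhaustion}, $\mu$ is carried by the image of $\bigsqcup\cD_I$. So (ii) follows from Theorem B once we have proved (i).

Suppose that $\Ind(\delta)\cong\Ind(\delta')$, with $\delta\in\cD_I$ and $\delta'\in\cD_{I'}$. Choose representatives in $T_\C$ of the infinitesimal characters. Then $z(\delta')=v\,z(\delta)$ for some $v\in W$. The $z(\delta')$ lie in countably many cosets of $\cT_{I'}$, and $z(\delta_t)=t^2z(\delta)$. So the $\delta$ for which this happens with $v\fa_I\not\subset\fa_{I'}$ form a null set. By symmetry, we may assume that $v\fa_I=\fa_{I'}$.

Then $\fc=v^{-1}\fa_{I'}^+$ is a chamber of $\fa_I$. It determines $I'$, and it determines the scalar $\delta'(z^{\varpi_{I'}})=\delta(z^{\varpi_\fc})$. By the first paragraph of the proof of Theorem B, it therefore determines $\delta'$. Hence $\Ind(\delta)$ has at most $n_I$ preimages.

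Conversely, let $\fc$ be a chamber of $\fa_I$, with associated subset $I'$. By Proposition \ref{cfunction}(i) and $(\ast)$, for almost every $\delta\in\cD_I$ we have $\Ind(\delta)\cong\Ind(\delta')$ for some $\delta'\in\Omega_{I'}$ such that $\delta'(z^{\varpi_{I'}})=\delta(z^{\varpi_\fc})$. By Proposition \ref{exhaustion} for $L_{I'}$, we may assume that $\delta'$ is induced from an element of $\cD_{I''}$ with $I''\subset I'$. We have just seen that then $\dim\fa_{I''}=\dim\fa_I=\dim\fa_{I'}$. So $I''=I'$ and $\delta'\in\cD_{I'}$.

Distinct chambers have distinct weights $\varpi_\fc$. For almost every $\delta$ they give distinct scalars $\delta(z^{\varpi_\fc})$, and hence distinct preimages. There are thus exactly $n_I$ preimages. Each belongs to a Levi subgroup $L_{I'}$ with $\fa_{I'}\in W_\fa\,\fa_I$, which is conjugate to $L_I$. \qed

\end{document}
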